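\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\vp}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\bC}{\mathbb C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Real}{Re}

\begin{document}

\title[Bergman kernel expansion under a lower Ricci bound]{Near-diagonal expansion of the Bergman kernel under a lower Ricci curvature bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

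\begin{abstract}
We prove the near-diagonal expansion of the Bergman kernel of $L^k$ with constants that are independent of the sectional curvature and the injectivity radius. Suppose that the Ricci curvature is bounded below and a unit ball is noncollapsed. Off a subset of volume $Cr^2$, the rescaled kernel is within $C/(kr^2)$ of the Bargmann--Fock kernel, for all $k\ge r^{-2}$ at once. If the scalar curvature and its first $N-1$ derivatives are bounded, the expansion holds to order $N$ off a set of volume $Cr^4$. The exponents and the number of derivatives are optimal. One consequence is a weak $L^1$ bound for the full curvature tensor.
\end{abstract}

\maketitle

\section{Introduction}

Let $(L,h)$ be a positive Hermitian holomorphic line bundle on a connected complex manifold $M$ of dimension $n$. In a local frame $e_L$ we write $h(e_L,e_L)=e^{-\vp}$. We assume that the K\"ahler metric
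\[
\omega=dd^c\vp:=\tfrac{\sqrt{-1}}{2\pi}\partial\bar\partial\vp
\]
is complete, and we denote its scalar curvature by $\rho$. The \emph{Bergman kernel} $K_k$ is the reproducing kernel of the holomorphic sections of $L^k$ that are square integrable for $\Vol=\omega^n/n!$.

\emph{Bochner coordinates} at $x_0$ consist of a holomorphic chart centered at $x_0$ and a frame in which $\vp=|z|^2+O(|z|^4)$. In such coordinates put
\[
\cK_k(u,v)=k^{-n}K_k\Big(\frac u{\sqrt k},\frac v{\sqrt k}\Big),\qquad
\cR_{N,k}=\cK_k-e^{u\cdot\bar v}\Big(1+\sum_{j=2}^N\frac{c_j(u,\bar v)}{k^{j/2}}\Big),
\]
with the polynomials $c_j$ recalled in \S\ref{s:coef}. For compact $M$ and $|u|,|v|\le1$ one has $\cR_{N,k}=O(k^{-(N+1)/2})$. This is the theorem of Zelditch, Catlin and Shiffman--Zelditch \cite{Ze,Cat,SZ}, which Hezari, Kelleher, Seto and Xu \cite[Theorem 1.1]{HKSX} proved by perturbing the Bargmann--Fock model. Its constant depends on the size of the chart and on many derivatives of $\vp$.

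The purpose of this paper is to remove that dependence. Our standing hypothesis, for a base point $o\in M$, is
\begin{equation}\label{hyp}
\Ric\ge-\Lambda,\qquad \Vol B_o(1)\ge v_0>0 .
\end{equation}

\begin{thm}\label{main}
Assume \eqref{hyp}, and let $N$ and $d$ be as in one of the following cases:
\begin{enumerate}
\item[(a)] $N=1$ and $d=2$, with no further hypothesis;
\item[(b)] $N\ge1$, $d=4$, and $|\nabla^j\rho|\le\Lambda$ for $0\le j\le N-1$.
\end{enumerate}
For each $0<r\le1$ there is a set $X_r\subset B_o(1)$ with
\[
\Vol X_r\le Cr^d
\]
such that every $x_0\in B_o(1)\setminus X_r$ is the center of Bochner coordinates, defined for $|z|<2r$, in which
\begin{equation}\label{est}
\|\cR_{N,k}\|_{C^m(|u|,|v|\le1)}\le C_m\,(kr^2)^{-\frac{N+1}2}
\qquad\text{for all }k\ge r^{-2},\ m\ge0 .
\end{equation}
For $j\le N$ the coefficients of $c_j$ are bounded by $Cr^{-j}$. The constant $C$ depends only on $n,\Lambda,v_0,N$, and $C_m$ only on these and $m$.
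\end{thm}

The set $X_r$ does not depend on $k$. Thus (a) says that the constant in the remainder $O(1/k)$, as a function of $x_0$, is uniformly bounded in weak $L^1$. Part (b) applies for every $N$ to K\"ahler--Einstein and constant scalar curvature metrics. In the appendix we show that neither $d=2$ nor, for $n\ge2$, $d=4$ can be increased. We also show that $N-2$ derivatives of $\rho$ do not suffice, and that the volume bound cannot be dropped. Unlike \cite{HKSX}, we take no derivatives in $x_0$.

On a fixed manifold, $\cE_k:=kr^2\cR_{1,k}$ converges to $r^2c_2e^{u\cdot\bar v}$. Under \eqref{hyp} alone there is no uniform rate for this convergence, but its fluctuations are uniformly bounded.

\begin{thm}\label{var}
In case (a), the set $X_r$ and the coordinates can be chosen so that, in addition,
\[
\sum_{i\ge0}|\cE_{k_{i+1}}(u,v)-\cE_{k_i}(u,v)|^3\le C
\]
whenever $|u|,|v|\le1$, $k_0\ge r^{-2}$ and $k_{i+1}\ge2k_i$.
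\end{thm}

This inequality passes to pointwise limits of the rescaled kernels along any sequence of such manifolds and points. Every such limit therefore has a two-term expansion with remainder $o(1/k)$.

Off the diagonal, $c_2$ involves the whole curvature tensor. This gives the first part of the next statement. The second part is a uniform version of Tian's theorem for the Bergman metrics $\omega_k=k^{-1}dd^c\log K_k(z,z)$.

\begin{cor}\label{cor}
Assume \eqref{hyp}. For all $\lambda>0$,
\[
\Vol\{x\in B_o(1):|\Rm(x)|>\lambda\}\le C(n,\Lambda,v_0)/\lambda .
\]
Moreover $|\omega_k-\omega|_\omega\le C/(kr^2)$ on $B_o(1)\setminus X_r$ for all $k\ge Cr^{-2}$, with $X_r$ as in (a).
\end{cor}

We have not been able to decide whether $\Rm$ is uniformly bounded in $L^1$.

The leading asymptotics go back to Tian \cite{T}, and the first coefficients were computed by Lu \cite{Lu} and Lu--Shiffman \cite{LuS}. Uniformity for data bounded in high $C^l$ norms is treated in \cite{DLM,DMN}. Under Ricci curvature hypotheses, the earlier work closest to ours concerns the diagonal. Donaldson--Sun \cite{DS} and Liu--Sz\'ekelyhidi \cite{LS} proved the partial $C^0$ estimate; see also \cite{Zha}. Zhou \cite{Zho} showed by a compactness argument that the normalized Bergman function tends to $1$ in $L^p$, uniformly over noncollapsed manifolds with Ricci curvature bounded below. An $L^1$ bound for the Ricci tensor is due to Liu--Sz\'ekelyhidi \cite{LS}, and without a polarization to Jiang--Liu \cite{JL}. We use this bound, the holomorphic charts of \cite{LS}, and the volume estimates for singular sets in \cite{CJN,JN}.

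\subsection{Sketch of proof}
In \S\ref{s:rem} we show that the expansion at $x_0$ needs only a Taylor estimate for $\vp$ at $x_0$, together with an averaged one for the volume form. That argument follows \cite{HKSX} and Berman--Berndtsson--Sj\"ostrand \cite{BBS}.

The main task is to prove these Taylor estimates at most points, with no upper bound on $\omega$. This is Proposition \ref{key}. It rests on Lemma \ref{lin}: near the flat potential, the error in linearizing the Monge--Amp\`ere equation is nonnegative, and its mass is superlinearly small. An iteration in the manner of Caffarelli and Savin \cite{Caf,Sa} then gives a Taylor estimate of order $7/2$. We reach the critical order $4$ using cancellation in singular integrals, as in the pointwise theory of Calder\'on--Zygmund \cite{CZ}. A covering argument gives Theorem \ref{main}(a) in \S\ref{s:glob}. Theorem \ref{var} and Corollary \ref{cor} are proved in \S\ref{s:c2}, and Theorem \ref{main}(b) in \S\ref{s:high}.

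\subsection{Notations and conventions}
Lengths are measured with $\sum\vp_{i\bar j}dz^id\bar z^j$. Geodesic balls are written $B_x(s)$, and $B(s)=\{|z|<s\}\subset\bC^n$. We put
\[
\omega_0=dd^c|z|^2,\qquad dV=\omega_0^n/n!,\qquad [g]_s=s^{-2n}\int_{B(s)}|g|\,dV .
\]
Integrals of functions on $\bC^n$ are taken against $dV$. We write $g''=(g_{i\bar j})$ and $\Delta g=\operatorname{tr}g''$, and $D$ denotes real derivatives. The radial fundamental solutions of $\Delta$ and $\Delta^2$ are $\Gamma_1$ and $\Gamma_2$.

A \emph{potential} is a smooth strictly plurisubharmonic (psh) function. With a potential $\vp$ we associate
\[
\psi=\vp-|z|^2,\qquad \Omega=\det\vp''=e^{-F},\qquad Q=\Delta\psi+F,\qquad \vp_s(z)=s^{-2}\vp(sz).
\]
Then $\Ric=F''$, so $\Ric\ge-\Lambda$ means that $F+\Lambda\vp$ is psh. Passing to $\vp_s$ replaces $F(z),Q(z),\Lambda$ by $F(sz),Q(sz),\Lambda s^2$. The positive constants $c,C$ may change from line to line. In \S\ref{s:loc} and \S\ref{s:key} they depend only on $n$.

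\section{Local construction}\label{s:loc}

\subsection{The coefficients}\label{s:coef}
Let $\Pi$ be the orthogonal projection of $L^2(\bC^n,e^{-|u|^2}dV)$ onto the Bargmann--Fock space $\mathcal F$, and let $e_v(u)=e^{u\cdot\bar v}$. Then
\begin{equation}\label{proj}
\Pi(u^\alpha\bar u^\beta e_v)=\partial_u^\beta(u^\alpha e_v).
\end{equation}
In Bochner coordinates expand $e^{-t^{-2}\psi(tu)}\Omega(tu)\sim\sum t^ja_j(u,\bar u)$ formally in $t$. Define
\begin{equation}\label{rec}
c_0=1,\qquad c_je_v=-\sum_{i=1}^j\Pi(a_ic_{j-i}e_v).
\end{equation}
These are the polynomials of \cite{HKSX}, and $c_1=0$. The coefficients of $c_j$ are universal polynomials in the Taylor coefficients of $\psi$ of order at most $j+2$. Replacing $\vp$ by $\vp_r$ multiplies $c_j$ by $r^j$.

\subsection{Flat potentials}
\begin{defn}
A potential $\vp$ is \emph{$\delta$-flat} if, on $B(1)$, we have $|\psi|\le\delta$, $[F]_1\le\delta$, and $F+\delta\vp$ is psh.
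\end{defn}

Psh functions that are bounded in $L^1(B(1))$ are uniformly bounded above and uniformly exponentially integrable on $B(7/8)$ \cite[\S4.4]{H}. Apply this to $F/\delta+\vp$. If $|\psi|\le1$, $[F]_1\le\delta$, $F+\delta\vp$ is psh and $\delta$ is small, we get
\begin{equation}\label{skoda}
F\le C\delta\ \text{ on }B(7/8),\qquad \big\|Fe^{|F|}\big\|_{L^{2n}(B(7/8))}\le C\delta .
\end{equation}

A real cubic polynomial $p$ close to $|z|^2$ can be written as
\[
p=2\Real g+|Hz|^2+2\Real\big(\gamma(z)\cdot\overline{Hz}\big).
\]
Here $g$ is a holomorphic polynomial, $H$ is a positive Hermitian matrix, and $\gamma$ is a homogeneous quadratic holomorphic map. Both $H$ and $\gamma$ depend smoothly on $p$. Put
\[
w_p=Hz+\gamma(z),\qquad \hat p=2\Real g+|w_p|^2=p+|\gamma|^2 .
\]
Fix a small ball of polynomials about $|z|^2$ on which $\|w_p'-I\|\le1/20$ in $B(1)$, and call its elements \emph{admissible}. In the chart $w_p$ and the frame $e^ge_L$, the potential becomes $\vp^p=(\vp-2\Real g)\circ w_p^{-1}$, and
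\begin{equation}\label{change}
\psi^p\circ w_p=\vp-\hat p,\qquad F^p\circ w_p=F+\log|\det w_p'|^2 .
\end{equation}
If $p$ is the cubic Taylor polynomial of $\vp$ at $0$, these are Bochner coordinates.

\subsection{The pointwise estimate}
For a function $a(s)$ of $s>0$, let $\|a\|_{V}$ be the supremum of $(\sum|a(s_{i+1})-a(s_i)|^3)^{1/3}$ over monotone sequences. A \emph{singular kernel} is a smooth function $Y$ on $\bC^n\setminus0$ that is homogeneous of degree $-2n$ and has mean zero on the unit sphere. For a compactly supported integrable matrix function $f$, set
\begin{align*}
\cM f(x)&=\sup_s\,[f(x+\cdot)]_s,\\
\cV f(x)&=\Big\|s^{-2n}\!\int_{|y|<s}f(x+y)\Big\|_V+\sup_Y\Big\|\int_{|y|>s}Y(y)f(x+y)\Big\|_V .
\end{align*}
The last supremum is over singular kernels of $C^{m_0}$ norm at most $1$ on the sphere, where $m_0=m_0(n)$ is large. The truncated singular integrals vanish for large $s$, so $\cV f$ also bounds their size. We have
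\begin{equation}\label{weak}
\big|\{\cM f+\cV f>\lambda\}\big|\le C\|f\|_{L^1}/\lambda .
\end{equation}
For $\cM$ this is the Hardy--Littlewood inequality. For the averages, and for a single $Y$ with constant $C\|Y\|_{C^1}$, it is the weak type variational inequality \cite{CJRW,MTX}. To take the supremum, expand $Y$ in an orthonormal basis $Y_1,Y_2,\dots$ of nonconstant spherical harmonics, ordered by degree. Then $\|Y_l\|_{C^1}\le Cl^a$ for some $a=a(n)$, and the coefficients of $Y$ are $O(l^{-a-4})$ if $m_0$ is large. Apply the inequality for $Y_l$ at the level $c\lambda l^{a+2}$ and sum over $l$.

\begin{prop}[Pointwise Taylor estimate]\label{key}
There is $\delta_1=\delta_1(n)>0$ with the following property. Let $\vp$ be $\delta_1$-flat, with cubic Taylor polynomial $p$ at $0$. Suppose that $F''=f$ on $B(1)$, where $f$ vanishes outside $B(5)$ and $\cM f(0)\le\delta_1$. Then:
\begin{enumerate}
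\item[(i)] $p$ is admissible, and $\vp^p_s$ is $C\delta_1s^{3/2}$-flat for $0<s\le1/2$;
\item[(ii)] if also $\cV f(0)\le1$, then $\vp^p_s$ is $Cs^2$-flat for $0<s\le c$.
\end{enumerate}
\end{prop}

We postpone the proof to \S\ref{s:key}.

\section{Remainder estimates}\label{s:rem}

\begin{prop}[Expansion at a point]\label{fock}
Let $\Ric\ge-\Lambda$, and take Bochner coordinates on $B(r)$ with $\Lambda r^2\le1$. Let $\psi,\Omega$ be associated with $\vp_r$, and let $R,\Omega_N$ be their Taylor polynomials of degrees $N+2$ and $N$. Suppose that the coefficients of $R$ are bounded by $A$, and that on $B(1)$
\begin{equation}\label{taylor}
|\psi-R|\le A|z|^{N+3},\qquad \Omega\ge1/A,\qquad [\Omega-\Omega_N]_s\le As^{N+1}\quad(s\le1).
\end{equation}
Then the inequality in \eqref{est} holds for $kr^2\ge C$, with constants depending only on $n,N,A,m$.
\end{prop}

\begin{proof}
Put $t=(kr^2)^{-1/2}$ and $\ell=t^{-1/4}$, and use the coordinate $u=\sqrt k\,z$ and the metric $k\omega$. The squared norm of a section $fe_L^k$ then has density
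\[
|f|^2We^{-|u|^2}dV,\qquad W(u)=e^{-t^{-2}\psi(tu)}\Omega(tu).
\]
The functional $fe_L^k\mapsto f(v)$ is represented by a holomorphic section $\cK^v$ with coefficient $\cK_k(\cdot,v)$. We take $|v|\le2$ throughout.

On $B(2\ell)$ we have $t^{-2}|\psi(tu)|\le Ct$, so $W\ge c$ there. Let $W_N=\sum_{j\le N}t^ja_j$ and $G_v=e_v\sum_{j\le N}t^jc_j$, with the $a_j,c_j$ of $\vp_r$. Taylor's formula for the exponential, and \eqref{taylor} on dyadic balls, give
\begin{equation}\label{W}
\int_{B(\ell)}|W-W_N|\,|G_v|\,e^{-|u|^2/2}\le Ct^{N+1}.
\end{equation}
By \eqref{rec}, $\Pi(W_NG_v)=e_v+O(t^{N+1})$ in $\mathcal F$. Let $\chi$ be a standard cutoff, supported in $B(\ell)$ and equal to $1$ on $B(\ell/2)$. Put $\sigma^v=\chi G_ve_L^k$, and let $P$ be the Bergman projection.

Let $\xi=fe_L^k$ be a global holomorphic section of norm $1$. Since $W\ge c$, the function $\tilde f=\Pi(1_{B(2\ell)}f)$ is bounded in $\mathcal F$. For $|u|\le\ell$ the mean value property gives
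\[
\int_{|y-u|<\ell}f(y)e^{u\cdot\bar y-|y|^2}=f(u)\int_{|y|<\ell}e^{-|y|^2}.
\]
By the Cauchy--Schwarz inequality, the rest of the integral defining $\tilde f(u)$ is $O(t^\infty)e^{|u|^2/2}$. So on $B(\ell)$ we have $|f|\le Ce^{|u|^2/2}$ and $|f-\tilde f|=O(t^\infty)e^{|u|^2/2}$. With \eqref{W} this yields
\[
\langle\xi,\sigma^v\rangle=\int_{\bC^n}\tilde f\,\overline{W_NG_v}\,e^{-|u|^2}+O(t^{N+1})=f(v)+O(t^{N+1}).
\]
Hence $\|P\sigma^v-\cK^v\|\le Ct^{N+1}$.

Since $k\ge2\Lambda$ and $M$ is complete, H\"ormander's estimate gives
\[
\|\sigma^v-P\sigma^v\|^2\le C\|\bar\partial\sigma^v\|^2
\le C\sup_{\ell/2\le|u|\le\ell}|G_v|^2e^{-|u|^2}\int_{B(\ell)}dd^c|u|^2\wedge(k\omega)^{n-1}.
\]
The last integral is $O(\ell^{2n})$ by the Chern--Levine--Nirenberg inequality. Therefore
\begin{equation}\label{peak}
\|\sigma^v-P\sigma^v\|=O(t^\infty),\qquad \|\sigma^v-\cK^v\|\le Ct^{N+1}.
\end{equation}
The function $\cK_k(u,v)-G_v(u)$ is holomorphic in $(u,\bar v)$, and $W\ge c$. The mean value inequality and Cauchy's estimates finish the proof.
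\end{proof}

\section{Local to global}\label{s:glob}

Given $\eps>0$, call $y\in M$ \emph{$r$-regular} if $B_y(r/\eps)$ is within pointed Gromov--Hausdorff distance $\eps r$ of the Euclidean ball of the same radius. We use three known results under \eqref{hyp}.

\begin{enumerate}
\item[(G1)] \cite[Theorem 1.4]{LS}. Let $\eps$ be small, $\Lambda r^2\le\eps$, and $y$ be $r$-regular. Then $B_y(6r)$ carries a holomorphic chart $z$ centered at $y$ and a potential $\vp$ for $\omega$ with
\[
\big||z|-\operatorname{dist}(y,\cdot)\big|\le\eps'r,\qquad \big|\vp-|z|^2\big|\le\eps'r^2 .
\]
Here $\eps'=\eps'(n,\eps)\to0$ as $\eps\to0$.
\item[(G2)] \cite[Theorem 1.7]{CJN}, \cite{JN}. For $r\le1$, the $r$-neighborhood of the set of points of $B_o(1)$ that are not $r$-regular has volume at most $C(n,\Lambda,v_0,\eps)r^2$. If $\Ric\le n\Lambda$ as well, then $r^2$ may be replaced by $r^4$.
\item[(G3)] \cite[\S1]{LS}, \cite{JL}. One has $\int_{B_o(2)}|\Ric|\,d\Vol\le C(n,\Lambda,v_0)$.
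\end{enumerate}

In \cite{CJN}, (G2) is stated for the quantitative strata, of which we use those of dimensions $2n-2$ and $2n-4$. A point outside the relevant stratum at scale $Cr$ is the center of an almost Euclidean ball of radius at least $Cr$, by \cite{CC} and \cite{CN} respectively. Volume convergence and volume comparison then make it $r$-regular. For $n=1$, the second assertion of (G2) follows from the injectivity radius bound. In \cite{LS}, (G3) is stated for $\rho$, which suffices because $|\Ric|\le\rho+2n\Lambda$.

\begin{lemma}[Flat charts]\label{chart}
For each $\delta>0$ there is $\eps=\eps(n,\delta)$ such that, in (G1), $\vp_{4r}$ is $\delta$-flat and $\omega\ge c(n)\omega_0$ on $B(4r)$. Moreover $B_y(r)\subset B(2r)$, $B(4r)\subset B_y(5r)$, and $e^{-\vp}=h(e_L,e_L)$ for a holomorphic frame on $B(4r)$.
\end{lemma}

\begin{proof}
Rescale so that $r=1$. For small $\eps$ the set $\{|z|\le5\}$ is compact in $B_y(6)$, so the image of the chart contains $B(5)$. The inclusions are clear. The frame exists because $L$ is trivial on a ball and two potentials differ by a pluriharmonic function. The Cheng--Yau gradient estimate for the harmonic functions $z^i$ gives $\omega\ge c\omega_0$ on $B(5)$, and hence $F\le C$.

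It remains to show that $F\to0$ in $L^1_{loc}(B(5))$ along every sequence of such charts with $\eps\to0$. Since $\vp\to|z|^2$ uniformly, $e^{-F}dV\to dV$ weakly. The psh functions $F+\eps\vp$ are bounded above and cannot tend to $-\infty$. So a subsequence converges in $L^1_{loc}$ to a psh function $F_\infty$, and $F_\infty\ge0$ by Fatou's lemma. By Demailly--Koll\'ar \cite[Theorem 0.2]{DK}, if psh functions $G_i$ converge in $L^1_{loc}$ to a locally bounded $G$, then $e^{-G_i}\to e^{-G}$ in $L^1_{loc}$. Thus $e^{-F_\infty}=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(a)]
Fix $\delta=\delta(n)$ much smaller than $\delta_1$, and take $\eps$ from Lemma \ref{chart}. Let $r\le r_0(n,\Lambda)$ be small and let $y$ be $r$-regular. We work with $\vp_r$ on $B(4)$ and its function $F$. Put $f=1_{B(3)}F''$ and $\mu=\|f\|_{L^1}$. The eigenvalues of $\vp''$ are at least $c$, so the largest is at most $C\det\vp''$. Hence
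\begin{equation}\label{mu}
\mu\le Cr^{2-2n}\int_{B_y(5r)}|\Ric|\,d\Vol .
\end{equation}
Let $E=\{x\in B(2):\cM f+\cV f>\delta_1\}$. By \eqref{weak}, $|E|\le C\mu$. We claim that also
\begin{equation}\label{E}
\int_Ee^{-F}\le C\mu .
\end{equation}
By \eqref{skoda}, $e^{-F}$ is bounded in $L^{2n}(B(3))$, so we may assume $\mu\le1$. The function $U=\Gamma_1*\operatorname{tr}f$ has norm at most $C\mu$ in $L^{2n/(2n-1)}(B(3))$. The harmonic function $F-U$ is therefore bounded on $B(2)$. So $e^{-F}\le C+|U|e^{-F}$ there, and H\"older's inequality gives \eqref{E}.

Let $x\in B(2)\setminus E$. After translating $x$ to $0$ and subtracting an affine function from the potential, we can apply Proposition \ref{key}(ii). Together with \eqref{skoda}, it gives Bochner coordinates in which
\[
|\psi|\le C|w|^4,\qquad \Omega\ge c,\qquad [\Omega-1]_s\le Cs^2\qquad(|w|,s\le c).
\]
This is \eqref{taylor} for $N=1$, on a ball of radius $cr$ in the original scale. So Proposition \ref{fock} applies at $x$.

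Now choose a maximal $r$-separated set $\{y_i\}$ of $r$-regular points of $B_o(1)$. The balls $B_{y_i}(r)$ cover the $r$-regular points of $B_o(1)$, and the balls $B_{y_i}(5r)$ have bounded overlap. Discard the points that are not $r$-regular, and the set $E$ of each chart. By (G2), \eqref{mu}, \eqref{E} and (G3), the discarded volume is at most
\[
Cr^2+Cr^2\int_{B_o(2)}|\Ric|\,d\Vol\le Cr^2 .
\]
This proves the theorem with $cr$ in place of $r$, for all $r\le r_0$. For the remaining radii take $X_r=B_o(1)$.
\end{proof}

\section{Proof of Proposition \ref{key}}\label{s:key}

We need two lemmas. In both, $\eps$ is smaller than a dimensional constant.

\begin{lemma}[Error of linearization]\label{lin}
If $\vp$ is $\eps$-flat, then $Q\ge0$ and $[Q]_{1/2}\le C\eps^{3/2}$.
\end{lemma}

\begin{lemma}[From averages to flatness]\label{abp}
Let $\vp$ be $\eps$-flat. If $F+\delta\vp$ is psh and $[\psi]_1+[\Delta F]_1\le\delta$, then $\vp_{1/8}$ is $C(\delta+\eps^{3/2})$-flat.
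\end{lemma}

We also use that $\Delta^2\psi=\Delta Q-\Delta F$. Thus on any smaller ball $B$,
\begin{equation}\label{rep}
\psi=b+\Gamma_1*(1_BQ)-\Gamma_2*(1_B\Delta F),\qquad \Delta^2b=0 .
\end{equation}

\begin{proof}[Proof of Proposition \ref{key}(i)]
Write $\delta=\delta_1$. For every admissible $p$, \eqref{change} shows that $(F^p)''$ is the push-forward of $F''$. Hence
\begin{equation}\label{force}
[\Delta F^p]_s\le C\delta,\qquad F^p+\delta\vp^p\ \text{ is psh}.
\end{equation}
This holds for $s\le1/2$, and for $s\le1$ when $p=|z|^2$.

Let $\theta\le1/36$ and $\kappa\ge1$, to be chosen below, and put $s_j=\theta^j$ and $\eps_j=\kappa\delta s_j^{3/2}$. Until they are chosen, $C$ is independent of $\theta,\kappa,\delta$. Starting from $p_0=|z|^2$, we construct cubic polynomials $p_j$ such that $\vp^{p_j}_{s_j}$ is $\eps_j$-flat and
\begin{equation}\label{incr}
\text{the coefficients of degree $i$ of $p_{j+1}-p_j$ are bounded by }C\eps_js_j^{2-i}.
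\end{equation}
Since $\sum\eps_j/s_j\le2\kappa\delta$, the $p_j$ stay admissible if $\kappa\delta$ is small. With the obvious notation, \eqref{incr} shows that $H_{j+1}-H_j=O(\eps_j)$ and that $\gamma_{j+1}-\gamma_j$ has coefficients $O(\eps_j/s_j)$. So
\begin{equation}\label{close}
|\hat p_{j+1}-\hat p_j|\le C\eps_js_j^2,\qquad |w_{j+1}'-w_j'|\le C\eps_j\qquad\text{on }B(s_j).
\end{equation}

Suppose that $p_j$ is given. Write $s=s_j$, $\eps=\eps_j$ and $\eta=\eps^{3/2}+\delta s^2\le2\eps$. Apply \eqref{rep} to $\vp^{p_j}_s$ on $B(1/2)$. By Lemma \ref{lin} and \eqref{force}, $[\psi-b]_{1/2}\le C\eta$. The biharmonic function $b$ therefore has $C^4$ norm at most $C\eps$ on $B(1/4)$. Let $T$ be its cubic Taylor polynomial, and put $T_*(z)=s^2T(w_j(z)/s)$. Then
\[
[\psi-T]_{9\theta}\le C\theta^4\eps+C_\theta\eta .
\]
The polynomial $T_*$ has degree at most $6$, and its coefficients of degree $i$ are $O(\eps s^{2-i})$. Let $p_{j+1}-p_j$ be its part of degree at most $3$. Then \eqref{incr} holds, and on $B(s)$
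\[
|\hat p_{j+1}-\hat p_j-T_*|\le|p_{j+1}-p_j-T_*|+\big||\gamma_{j+1}|^2-|\gamma_j|^2\big|\le C\eps s^{-2}|z|^4 .
\]

Now consider the potential $\vp^{p_{j+1}}_{8\theta s}$. Its unit ball lies in $\{|w_j|<9\theta s\}$. By \eqref{change} and \eqref{close} it is $C_\theta\eps$-flat. By the last two displays and \eqref{force}, it satisfies the other hypotheses of Lemma \ref{abp} with the constant $C\theta^2\eps+C_\theta\eta$. So $\vp^{p_{j+1}}_{\theta s}$ is flat with constant
\[
C\theta^2\eps+C_\theta(\eps^{3/2}+\delta s^2)\le\big(C\theta^2+C_\theta(\kappa\delta)^{1/2}+C_\theta/\kappa\big)\eps .
\]
Choose first $\theta$ small, then $\kappa$ large, then $\delta$ small. The right side is then at most $\theta^{3/2}\eps=\eps_{j+1}$, which completes the induction.

By \eqref{incr} the $p_j$ converge to an admissible $p$, and \eqref{close} holds with $p$ in place of $p_{j+1}$. Comparing with $p_j$ for $s_{j+1}<2s\le s_j$, we see that $\vp^p_s$ is $C\delta s^{3/2}$-flat. In particular $\vp-p=O(|z|^{7/2})$, so $p$ is the Taylor polynomial of $\vp$.
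\end{proof}

\begin{proof}[Proof of Proposition \ref{key}(ii)]
Let $\psi,F,Q$ now belong to $\vp^p$, and let $B=B(1/4)$. By (i), Lemma \ref{lin} and \eqref{force},
\begin{equation}\label{data}
[Q]_s\le Cs^{9/4},\qquad [\Delta F]_s\le C\qquad(s\le1/4).
\end{equation}
For $i=1,2$, let $R_i(x,y)$ be $\Gamma_i(x-y)$ minus its cubic Taylor polynomial in $x$ at $0$. It is homogeneous of degree $2i-2n$ in $(x,y)$. This remains true when $\Gamma_i$ contains a logarithm, since scaling then adds a polynomial of degree at most $2$. For $|y|\le2s$, scaling to $s=1$ gives
\[
[R_i(\cdot,y)]_s\le Cs^3|y|^{2i-2n-3}.
\]
For $|x|\le s$ and $|y|>2s$, Taylor's formula gives
\[
R_i(x,y)=\sum_{|a|=4}\frac{x^a}{a!}D^a\Gamma_i(y)+O\big(s^5|y|^{2i-2n-5}\big).
\]

Put $I_1=\int_BR_1(\cdot,y)Q(y)$ and $I_2=\int_BR_2(\cdot,y)\Delta F(y)$. We sum these bounds over dyadic annuli in $y$, using \eqref{data}. The integrals $\int_B|D^a\Gamma_1|Q$ with $|a|=4$ are bounded, and the ball $|y|<2s$ contributes $O(s^{1/4})$ to them. Hence $I_1$ is a quartic form with bounded coefficients, up to an error with $[\,\cdot\,]_s\le Cs^{17/4}$. In the same way,
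\begin{equation}\label{I2}
[I_2]_s\le Cs^4\Big(1+\sum_{|a|=4}\Big|\int_{2s<|y|<1/4}D^a\Gamma_2\,\Delta F\Big|\Big).
\end{equation}

Let $Y=D^a\Gamma_2$. In the original coordinates,
\begin{equation}\label{pull}
w_p^*(\Delta F\,dV)=\sum\beta^{i\bar j}(z)f_{i\bar j}(z)\,dV,
\end{equation}
with $\beta$ bounded in $C^1$. Also $Y(w_p(z))\beta(z)=Y(Hz)\beta(0)+O(|z|^{1-2n})$. The error term contributes at most $C\cM f(0)$ to the integral in \eqref{I2}. So does changing its domain to $\{|z|>2s\}$, which affects only the regions $|z|\approx s$ and $|z|\approx1$. The function $Y(Hz)$ is a combination of first derivatives of functions homogeneous of degree $1-2n$, so it is a singular kernel. What remains is therefore at most $C\cV f(0)$. Thus $[I_2]_s\le Cs^4$.

In \eqref{rep}, $b$ is bounded in $C^5(B(1/8))$. So $\psi$ equals a cubic polynomial plus a term with $[\,\cdot\,]_s\le Cs^4$. The cubic vanishes because $\psi=O(|w|^{7/2})$. We conclude that, for a quartic form $P_4$ with bounded coefficients,
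\begin{equation}\label{four}
[\psi-P_4+I_2]_s\le Cs^{17/4},\qquad[\psi]_s\le Cs^4\qquad(s\le1/8).
\end{equation}
Finally, apply Lemma \ref{abp} to $\vp^p_s$ with $\eps=Cs^{3/2}$ and $\delta=Cs^2$.
\end{proof}

It remains to prove the two lemmas.

\begin{proof}[Proof of Lemma \ref{lin}]
Let $\lambda_i$ be the eigenvalues of $\vp''$. Put $\lambda_I=\prod_{i\in I}\lambda_i$ and $q(x)=x-1-\log x\ge0$. Then $Q=\sum q(\lambda_i)\ge0$.

Take a cutoff $\chi$ supported in $B(3/4)$ and equal to $1$ on $B(5/8)$. By the Chern--Levine--Nirenberg inequality,
\[
\int\chi\,(\omega^j-\omega_0^j)\wedge\omega_0^{n-j}=\sum_{i<j}\int\psi\,dd^c\chi\wedge\omega^i\wedge\omega_0^{n-1-i}=O(\eps).
\]
This says that $\int\chi\sum_{|I|=j}(\lambda_I-1)=O(\eps)$. Since $\sum_{|I|=j}\log\lambda_I=-\binom{n-1}{j-1}F$, we get $\int\chi\,q(\lambda_I)\le C\eps$ for every $I$. Now $|x-1|\le C(q(x)+\sqrt{q(x)})$. So each form $\omega^j-\omega_0^j$ has norm at most $C\eps^{1/2}$ in $L^1(B(5/8))$.

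Next take $\chi$ supported in $B(5/8)$ and equal to $1$ on $B(1/2)$. Then
\[
\int\chi\,(e^{-F}-1-\Delta\psi)\,\omega_0^n=\sum_{j<n}\int\psi\,dd^c\chi\wedge(\omega^j-\omega_0^j)\wedge\omega_0^{n-1-j}=O(\eps^{3/2}).
\]
By \eqref{skoda}, $\int\chi(e^{-F}-1+F)=O(\eps^2)$. Subtracting gives $\int\chi Q\le C\eps^{3/2}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{abp}]
We may assume $\delta\le\eps$. Put $\eta=\delta+\eps^{3/2}$, and let $\varrho$ be a radial mollifier supported in $B(1/8)$. On $B(3/8)$,
\[
F=Q*\varrho-\psi*\Delta\varrho+\Delta F*(\Gamma_1-\Gamma_1*\varrho).
\]
The last kernel is integrable and supported in $B(1/8)$. Hence $[F]_{3/8}\le C\eta$ by Lemma \ref{lin}. Applying \eqref{skoda} to $\vp_{3/8}$, we get $F\le C\eta$ and $\|e^{-F/n}-1\|_{L^{2n}}\le C\eta$ on $B(1/4)$. Since $\Delta\psi\ge-F$, the mean value inequality gives $\psi\le C\eta$ on $B(1/8)$.

For the lower bound we use the Alexandrov--Bakelman--Pucci method, as in \cite{Bl}. Let $z_0$ maximize $-(1/4-|z|)^{2n}\psi(z)$ over $|z|\le1/4$. We may assume that the maximum is positive. Put $a=1/4-|z_0|$ and $\nu=-\psi(z_0)$. We must show that $a^{2n}\nu\le C\eta$.

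Let $\tau=4^{n+1}\nu/a^2$. If $\tau>1$, then $a^{2n}\nu\le C\nu^{n+1}\le C\eps^2$, and we are done. Suppose $\tau\le1$. On the ball $|z-z_0|\le a/2$ we have $\psi\ge-4^n\nu$. So $U=\psi+\tau|z-z_0|^2$ is nonnegative on its boundary, while $U(z_0)=-\nu$. For each real covector $\xi$ with $|\xi|\le\nu/a$, the function $U-\xi(z-z_0)$ therefore attains its minimum over this ball in the interior. Let $\Sigma$ be the set of all these minimum points. On $\Sigma$ we have $D^2U\ge0$ and $\psi\le-\nu/2$, so $|\Sigma|\le C\delta/\nu$.

Since $\vp''=U''+(1-\tau)I$, Minkowski's determinant inequality gives $(\det U'')^{1/n}\le e^{-F/n}-1+\tau$ on $\Sigma$. Also $\det D^2U\le4^n(\det U'')^2$ wherever $D^2U\ge0$. By the area formula,
\[
(\nu/a)^{2n}\le C\int_\Sigma\det D^2U\le C(\nu/a^2)^{2n}\,\delta/\nu+C\eta^{2n}.
\]
So either $a^{2n}\nu\le C\delta$ or $\nu\le Ca\eta$. In both cases $a^{2n}\nu\le C\eta$.
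\end{proof}

\section{Analysis of the coefficients}\label{s:c2}

\begin{lemma}[Recovery of the curvature]\label{curv}
If the conclusion of Theorem \ref{main} holds at $x_0$, then $|\nabla^j\Rm(x_0)|\le C'r^{-j-2}$ for $j\le N-1$. Here $C'$ depends only on $n$, $N$ and the constants in that conclusion.
\end{lemma}

\begin{proof}
Since $\vp$ is smooth, Proposition \ref{fock} holds at order $N+1$ with some constants. Letting $k\to\infty$ in \eqref{est} shows that $r^{N+1}c_{N+1}$ is bounded. So the coefficients $c_2,\dots,c_{N+1}$ of $\vp_r$ are bounded. Let $\psi_{(i)}$ be the term of degree $i$ in the Taylor series of $\vp_r$. By \eqref{proj} and \eqref{rec}, the part of $c_j$ of degree $j+2$ is $\psi_{(j+2)}(u,\bar v)$ plus a universal polynomial expression in $\psi_{(4)},\dots,\psi_{(j+1)}$. By induction, the Taylor coefficients of $\vp_r$ are bounded up to order $N+3$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
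By Lemma \ref{curv}, $X_r$ contains the points of $B_o(1)$ where $|\Rm|>C'r^{-2}$. This proves the first claim for $\lambda\ge C'$, and volume comparison proves it for $\lambda<C'$. At $x_0\notin X_r$ the matrix of $\omega$ is $I$, and that of $\omega_k$ is $\partial_u\partial_{\bar v}\log\cK_k(0,0)$. So the second claim follows from \eqref{est}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{var}]
We use the points and charts of \S\ref{s:glob}, and the notation of the proof of Proposition \ref{key}(ii). Put $t=(kr^2)^{-1/2}$. Terms that are $O(t^{1/4})$ are summable along $(k_i)$, and terms independent of $k$ cancel.

Take $\sigma^v=\chi e_ve_L^k$ as in \S\ref{s:rem}, and let $\Phi(y)=e^{y\cdot\bar v+u\cdot\bar y-|y|^2}$. By \eqref{peak}, $\langle\cK^v-\sigma^v,\cK^u-\sigma^u\rangle=O(t^4)$. Expanding this product and using \eqref{peak} again, we get
\[
\cK_k(u,v)=e^{u\cdot\bar v}-\int\chi^2(W-1)\Phi+O(t^4).
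\]
By Proposition \ref{key}(ii) and \eqref{skoda}, replacing $W-1$ by $\log W=-t^{-2}\psi(ty)-F(ty)$ costs $O(t^4)$. Also $F=Q-\Delta\psi$, and $[Q]_s\le Cs^3$ by Lemma \ref{lin}. Integrating by parts gives, with $\zeta=(1-\Delta)\Phi$,
\[
\cE_k=\int\chi^2\,t^{-4}\psi(ty)\,\zeta(y)+O(t).
\]
Insert \eqref{four} and use the homogeneity of $R_2$. Then
\[
\cE_k=\text{const}-t^{-2n}\int_B\Theta(y/t)\,\Delta F(y)+O(t^{1/4}),\qquad \Theta(y)=\int R_2(x,y)\zeta(x)\,dV(x).
\]
Since $\zeta$ is a Schwartz function, there is a linear combination $Y$ of the $D^a\Gamma_2$, $|a|=4$, such that for each $j$
\begin{equation}\label{Theta}
|D^j\Theta|\le C_j|y|^{1-2n-j}\quad(|y|\le1),\qquad |D^j(\Theta-Y)|\le C_j|y|^{-1-2n-j}\quad(|y|\ge1).
\end{equation}

Pull the integral back by \eqref{pull}. Replace $w_p(z)$ by $Hz$, $\beta(z)$ by $\beta(0)$, and the domain by $B(5)$. By \eqref{Theta}, the change in the kernel is a function of size $O(|z|^{1-2n})$ independent of $t$, plus $O(|z|^{1-2n}\min(1,t/|z|))$. Since $\cM f(0)\le1$, the integral changes by a constant plus $O(t\log(1/t))$. It remains to bound
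\[
\Big\|t^{-2n}\int\Theta(Hz/t)f(z)\Big\|_V .
\]
Write $\Theta(Hz)=\Theta_0(|z|)+\Theta_1(z)$, where $\Theta_0$ is the spherical mean. Then
\[
\Theta(Hz)=\int_0^\infty\big(Y_\tau(z)1_{|z|>\tau}-\Theta_0'(\tau)1_{|z|<\tau}\big)\,d\tau,\qquad
Y_\tau(z)=|z|^{-2n}\partial_\tau\big(\tau^{2n}\Theta_1(\tau z/|z|)\big).
\]
Each $Y_\tau$ is a singular kernel. Since $Y(Hz)$ is one too, \eqref{Theta} gives $\|Y_\tau\|_{C^{m_0}}+\tau^{2n}|\Theta_0'(\tau)|\le C\min(1,\tau^{-2})$. By Minkowski's inequality the variation is at most $C\cV f(0)\le C$.
\end{proof}

\section{Higher order expansion}\label{s:high}

\begin{proof}[Proof of Theorem \ref{main}(b)]
Since $\rho\le\Lambda$, we now have $-\Lambda\le\Ric\le n\Lambda$. Fix a small $\delta=\delta(n)$. Take a chart from Lemma \ref{chart} at an $s$-regular point, where $s\le r_0(n,\Lambda)$, and write $\vp$ for $\vp_s$.

Both $F+n\Lambda s^2\vp$ and $-F+n\Lambda s^2\vp$ are psh. So $|F|\le C\delta$ on $B(7/2)$, by the mean value inequality. As $\omega\ge c\omega_0$, it follows that $\omega\le C\omega_0$ and $|F''|\le C\delta$ there. Proposition \ref{key}(i) then applies at every $x\in B(5/2)$. It shows that $\vp$ is within $C|z-x|^{7/2}$ of its cubic Taylor polynomial at $x$, whose coefficients are bounded. In particular $\vp$ is bounded in $C^3(B(5/2))$.

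We bootstrap on slightly shrinking balls, using
\[
\vp^{i\bar j}F_{i\bar j}=s^2\rho,\qquad \log\det\vp''=-F .
\]
Suppose that $\vp$ is bounded in $W^{l+3,q}$ for all $q<\infty$, where $0\le l\le N-1$. Then the metric is bounded in $C^{l,1/2}$, so the hypothesis bounds $s^2\rho$ in $C^l$. The first equation bounds $F$ in $W^{l+2,q}$. Differentiating the second $l+2$ times bounds $\vp$ in $W^{l+4,q}$. By induction, $\vp$ is bounded in $W^{N+3,q}(B(9/4))$, and hence in $C^{N+2}$.

Take $q=2n+4$ and put
\[
\mathcal A=1+\big(\cM(1_{B(9/4)}|D^{N+3}\vp|^q)\big)^{1/q}.
\]
Then $|\{x\in B(2):\mathcal A>\lambda\}|\le C\lambda^{-q}$. In the Bochner coordinates $w_p$ at $x\in B(2)$, Morrey's inequality gives
\[
|D^{N+2}\vp^p(w)-D^{N+2}\vp^p(0)|\le C\mathcal A(x)|w|\qquad(|w|\le c).
\]
Hence $|\psi-R|\le C\mathcal A(x)|w|^{N+3}$ and $|\Omega-\Omega_N|\le C\mathcal A(x)|w|^{N+1}$. If $r\le s$ and $\mathcal A(x)\le(s/r)^{N+1}$, then \eqref{taylor} holds with a uniform constant on a ball of radius $cr$ in the original scale. For $r\le s$, the other points of $B(2)$ form a subset of $M$ of volume at most $Cs^{2n}(r/s)^q$.

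For $x\in B_o(1)$, let $s(x)$ be the largest number $s=2^{-i}r_0$, $i\ge0$, such that $x$ is $s$-regular. It exists because $M$ is smooth. By (G2) and noncollapsing, the set $\{s(x)=s\}$ is covered by at most $Cs^{4-2n}$ balls of radius $s$ centered in it. Discard these balls when $s<r$, and the subsets just described when $s\ge r$. The discarded volume is at most
\[
C\sum_{s<r}s^4+C\sum_{s\ge r}s^4(r/s)^q\le Cr^4 .
\]
Proposition \ref{fock} applies at every remaining point, and \S\ref{s:coef} gives the bounds on the $c_j$. We rename $cr$ as $r$, as in \S\ref{s:glob}.
\end{proof}

\section{Appendix: sharpness}

In all the examples $L$ is trivial and $\vp$ is globally defined, so we may multiply $\vp$ by any positive constant.

\smallskip\noindent\emph{The exponent $2$.}
Give $\bC$ the metric $\vp''=(1+|z|^2)^{-1/2}$, and take the product with flat $\bC^{n-1}$. This metric has $\Ric\ge0$ and Euclidean volume growth, and it is not flat at the origin. The potentials $\tau^2\vp$, $0<\tau\le1$, satisfy \eqref{hyp} uniformly. They have $|\Rm|\ge c\tau^{-2}$ on a subset of $B_o(1)$ of volume $c\tau^2$. If $\tau$ is a small multiple of $r$, Lemma \ref{curv} puts this subset in $X_r$. So $\Vol X_r\ge cr^2$.

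\smallskip\noindent\emph{The exponent $4$.}
For $n\ge2$, take the product of $\bC^{n-2}$ with the complete Ricci-flat metric on the affine quadric $z_1^2+z_2^2+z_3^2=1$ \cite{St}. This is the Eguchi--Hanson metric. It has a global potential and Euclidean volume growth, and it is not flat. The same scaling gives $\Vol X_r\ge cr^4$.

\smallskip\noindent\emph{The number of derivatives.}
For $N\ge2$, let $\vp=|z|^2+\tau^{N+2}\cos(\Real z_1/\tau)$ on $\bC^n$, with $\tau\to0$. Then \eqref{hyp} holds uniformly, and $\nabla^j\Rm$ is bounded for $j\le N-2$. But $|\nabla^{N-1}\rho|\to\infty$ in measure. By Lemma \ref{curv}, for fixed $r$ the volume of the set where the conclusion of order $N$ holds tends to $0$.

Now take $N=2$ and fix $k$. Then $\cK_k(0,0)\to1$ uniformly in $x_0$ as $\tau\to0$, whereas $c_2(0,0)=\rho/2$ oscillates with amplitude bounded below. So there is no uniform rate in Theorem \ref{var}.

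\smallskip\noindent\emph{The volume bound.}
Take the flat cylinder $\bC/\tau\mathbb Z$ with $\vp=2(\operatorname{Im}z)^2$. By Koebe's theorem, no point has Bochner coordinates on $B(2r)$ when $r>\tau$. For $r=2\tau$ we get $\Vol X_r=\Vol B_o(1)\ge cr$. So the constant in $\Vol X_r\le Cr^2$ must depend on $v_0$.

\end{document}
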